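\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ecl}{ecl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Exponential points on translates of a rotund variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zilber conjectured that every free and rotund subvariety $V$ of $\C^n\times\Gm^n(\C)$ contains a point $(z,e^z)$. We prove that every rotund $V$, in every dimension, contains a point $(z,ae^z)$ whenever the coordinates of $a$ are exponentially-algebraically independent over a countable field of definition of $V$. More generally, it is enough that $a$ satisfies an inequality of Schanuel type, and one exponentially transcendental parameter can ensure this. In particular, the translates of $V$ that miss the graph of exponentiation are confined to a countable union of local analytic hypersurfaces. The proof rests on a Lefschetz theorem for the solution sets of such systems.
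\end{abstract}

\maketitle

\section{Introduction}

This paper concerns Zilber's exponential-algebraic closedness conjecture \cite{Z1,Z2}. Write $G^n=\C^n\times\Gm^n(\C)$.

\begin{conj}\label{EAC}
Every free and rotund irreducible subvariety of $G^n$ contains a point of the form $(z,e^z)$.
\end{conj}

An integer matrix $M$ with $n$ columns acts by $M(z,w)=(Mz,w^M)$. An irreducible $V\subseteq G^n$ is \emph{rotund} if $\dim MV\geq\operatorname{rank}M$ for all $M$. It is \emph{free} if neither $\chi\cdot z$ nor $w^\chi$ is constant on $V$ for any non-zero $\chi\in\Z^n$. Bays and Kirby \cite{BK} showed that Conjecture \ref{EAC} implies Zilber's quasiminimality conjecture, according to which every subset of $\C$ definable in the complex exponential field is countable or cocountable.

In Zilber's programme, Schanuel's conjecture and the conjecture on intersections with tori restrict the solutions of overdetermined systems, while Conjecture \ref{EAC} supplies solutions to the other systems. On the overdetermined side there are unconditional results when a parameter is sufficiently transcendental. Bays, Kirby and Wilkie \cite{BKW} proved a Schanuel property for exponentially transcendental powers. Boxall \cite{B} used it to answer Levin's question, on points of a curve with a power on another curve, when the curves are not both defined over $\overline{\mathbb{Q}}$. We prove a result of this kind on the existence side, for all rotund varieties.

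Throughout, $K$ is a countable algebraically closed subfield of $\C$. For $a\in\Gm^n(\C)$ let $\Gamma_a=\{(z,ae^z):z\in\C^n\}$, with products taken coordinatewise. We say that $a$ has the \emph{Schanuel property} over a subfield $k\subseteq\C$ if
$$\td(z,ae^z/k)\geq n\quad\text{for all }z\in\C^n.$$

\begin{thm}\label{main}
Suppose $a\in\Gm^n(\C)$ has the Schanuel property over $K$. Let $V\subseteq G^n$ be an irreducible subvariety defined over $K$. Then $V$ meets $\Gamma_a$ if and only if $V$ is rotund. In that case $V\cap\Gamma_a$ contains a point that is generic in $V$ over $K$.
\end{thm}

The hypothesis on $a$ can be verified unconditionally in many cases.

\begin{cor}\label{explicit}
Let $V\subseteq G^n$ be a rotund subvariety defined over $K$. Then $V$ contains a point $(z,ae^z)$ in each of the following cases.
\begin{enumerate}
\item The coordinates of $a$ are exponentially-algebraically independent over $K$.
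\item We have $a=e^{b+\lambda\beta}$, where $b,\beta\in\C^n$, the coordinates of $\beta$ are algebraically independent over $K$, and $\lambda\in\C$ is exponentially transcendental over $K(b,\beta)$. For given $b$ and $\beta$, this excludes only countably many $\lambda$.
\item The point $a$ lies outside a certain countable union of locally closed complex submanifolds of $\Gm^n(\C)$ of dimension less than $n$. This union depends only on $K$ and $n$.
\end{enumerate}
\end{cor}

Hypersurfaces of exceptions do occur. The rotund variety defined in $G^2$ by $z_1=0$ and $z_2(w_1-1)=1$ misses $\Gamma_a$ whenever $a_1=1$. We also obtain a case of the quasiminimality conjecture, with any number of quantified variables.

\begin{thm}\label{qm}
Suppose $a\in\Gm^n(\C)$ has the Schanuel property over $K$. Let $W\subseteq\C\times G^n$ be constructible over $K$. Then $\{t\in\C:(t,z,ae^z)\in W\text{ for some }z\in\C^n\}$ is countable or cocountable.
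\end{thm}

Conjecture \ref{EAC} itself is not proved here, and neither is quasiminimality in full. They concern the point $a=(1,\ldots,1)$, which does not have the Schanuel property in our sense. The obstacle is described at the end of the paper.

Earlier cases of Conjecture \ref{EAC} restrict the projection of $V$ to $\C^n$. It is dominant in the work of Brownawell and Masser \cite{BM} (see also \cite{DFT,AKM}) and a curve in that of Mantova and Masser \cite{MM}. Gallinaro \cite{G}, extending \cite{Z1}, treated products of a linear space with a subvariety of $\Gm^n$. A survey is given in \cite{AG}. For arbitrary rotund $V$, the closest published result that we know is due to Kirby \cite{K2}. He showed that the image of $V$ under the map
$$\delta(z,w)=we^{-z}$$
has non-empty interior, so that $V$ meets $\Gamma_a$ for \emph{some} $a$ in any dense set. That is a local statement. Theorem \ref{main} is a global one, in the spirit of Picard's theorem. Fatou--Bieberbach maps show that nothing like it holds for general holomorphic maps, and Dembner \cite{D} has shown that quasiminimality can fail for an entire function of one variable.

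Our results follow from the next theorem. All homology is singular homology with coefficients in $\mathbb{F}_2$, and $H_q(X,A)$ means $H_q(X,X\cap A)$.

\begin{thm}\label{lefschetz}
Let $U$ be a smooth quasi-projective variety with morphisms $(z,w):U\to G^n$ and $g:U\to\C^m$, all defined over $K$. Suppose $(\delta,g)$ has rank at least $n+\rho$ at every point of $U$. Let $c_1,\ldots,c_m\in\C$ be algebraically independent over $K$ and let $a$ have the Schanuel property over $K(c)$. Put $Y=\{p\in U:\delta(p)=a\}$ and $A=\bigcup_i\{g_i=c_i\}$. Then $H_q(Y,A)=0$ for all $q<\rho$.
\end{thm}

For $n=0$ this is a form of the Lefschetz theorem for quasi-projective varieties \cite{GM}. Simpson \cite{S} proved a theorem of related type for the leaves of a single holomorphic one-form.

We argue by induction on $n$. The set $Y$ is written as an intersection of hypersurfaces in a larger manifold, in such a way that every proper subfamily involves fewer exponentials. This is a toric version, in the manner of Cox \cite{C}, of the join construction in Deligne's proof of the Fulton--Hansen theorem (see \cite{FL}). The full family is treated by Morse theory, following Andreotti and Frankel \cite{AF}, and this produces approximate solutions. To make them exact we must keep away from places where an overdetermined system is very nearly solved. We do so with an auxiliary polynomial, similar to those used by Yamanoi \cite{Y} for subvarieties of codimension two.

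Section 2 contains consequences of Ax's theorem and two topological lemmas. In Section 3 we deal with the near misses just mentioned. In Section 4 we construct the larger manifold and pass from approximate solutions to exact ones. The main results are proved in Section 5.

\section{Ax's theorem and two topological lemmas}

The forms $\omega_j=d\log\delta_j=dw_j/w_j-dz_j$ are algebraic and defined over $\mathbb{Q}$. By a \emph{projection} we mean a surjective homomorphism $M:\Z^n\to\Z^k$, with $0\leq k\leq n$. It is enough to test rotundity on projections. The following is Theorem 3 of \cite{A}, in geometric form.

\begin{fact}\label{ax}
Let $F$ be a connected complex submanifold of a fibre of $\delta:G^n\to\Gm^n(\C)$. Let $l$ be the dimension of the $\mathbb{Q}$-span of $z_1|_F,\ldots,z_n|_F$ modulo constants. Then the Zariski closure of $F$ has dimension at least $l+\dim F$.
\end{fact}

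The next lemma is essentially known (compare Section 6 of \cite{K2}).

\begin{lem}\label{rank}
Let $Z\subseteq G^n$ be irreducible. The generic rank $r$ of $\delta$ on $Z$ is the minimum of $\dim MZ+n-k$ over all projections $M:\Z^n\to\Z^k$. In particular, $Z$ is rotund if and only if $r=n$.
\end{lem}

\begin{proof}
Since $\delta^M$ factors through $MZ$, the rank is at most this minimum. Choose a smooth point $p\in Z$ at which $\delta$ has rank $r$ and at which the fibre of $Z\to MZ$ has dimension $\dim Z-\dim MZ$ for every $M$. Let $F$ be a small connected neighbourhood of $p$ in its fibre of $\delta|_Z$. Let the rows of $M$ be a basis of the group of $\chi\in\Z^n$ for which $\chi\cdot z$ is constant on $F$. Then $M$ is a projection and $M(z,w)$ is constant on $F$. Fact \ref{ax} gives $\dim Z-\dim MZ\geq(n-k)+(\dim Z-r)$, as required.
\end{proof}

\begin{lem}\label{basic}
Suppose $a$ has the Schanuel property over $K$.
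\begin{enumerate}
\item So does $(ab)^M$, for every projection $M$ and every $b\in\Gm^n(K)$.
\item The locus over $K$ of every point of $\Gamma_a$ is rotund.
\item If $U$ is a smooth variety with a morphism to $G^n$, both over $K$, then $a$ is a regular value of $\delta$ on $U$.
\item For all but countably many $\gamma\in\C$, the point $a$ has the Schanuel property over $K(\gamma)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The property is preserved by $\mathrm{GL}_n(\Z)$ and by multiplication by $b$. So we may assume that $b=1$ and that $M$ picks out the first $k$ coordinates. Given $z_1,\ldots,z_k$, choose $z_j$ with $a_je^{z_j}=1$ for $j>k$. These add at most $n-k$ to the transcendence degree, and the claim follows.

(2) This is immediate from (1).

(3) Let $\delta(p)=a$. The locus of $p$ over $K$ dominates a rotund variety, by (2). By Lemma \ref{rank}, the $\omega_j$ are independent on a dense open subset of this locus. That subset is defined over $K$, so it contains $p$.

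(4) If the property fails over $K(\gamma)$, then $\gamma$ is algebraic over $K(p)$ for some $p\in\Gamma_a$ with $\td(p/K)=n$. By (3), such a $p$ is isolated in the intersection of $\Gamma_a$ with its locus. There are countably many loci, so there are countably many such $p$.
\end{proof}

Let $\ecl$ denote exponential-algebraic closure in $\C$. It is a pregeometry \cite{K1}, and the closure of a countable set is countable (Lemma 5.12 of \cite{Z2}). We use the following consequence of Theorem 1.2 of \cite{K1}.

\begin{fact}\label{kirby}
Let $L=\ecl(L)\subseteq\C$. If the coordinates of $u\in\C^n$ span a $\mathbb{Q}$-vector space of dimension $l\geq1$ modulo $L$, then $\td(u,e^u/L)\geq l+1$.
\end{fact}

\begin{prop}\label{examples}
In each of the three cases of Corollary \ref{explicit}, the point $a$ has the Schanuel property over $K$.
\end{prop}

\begin{proof}
Let $w=ae^z$. For (1), note that the coordinates of $a$ lie in $\ecl(z,w)$. So the $\ecl$-dimension of $(z,w)$ over $K$ is at least $n$, and hence so is its transcendence degree.

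For (2), let $L=\ecl(K,b,\beta)$ and $u=z+b+\lambda\beta$, so that $w=e^u$. Let $l$ be the dimension of the $\mathbb{Q}$-span of $u$ modulo $L$. By Fact \ref{kirby}, $\td(z,w/L(\lambda))\geq l$. There is a projection $M$ of rank $n-l$ with $Mu\in L^{n-l}$. Then $Mz=v-\lambda M\beta$ for some $v\in L^{n-l}$. As $\lambda$ is transcendental over $L$, if a non-zero polynomial over $K$ vanished at $Mz$ then its top homogeneous part would vanish at $M\beta$. This is impossible. So $\td(Mz/K)=n-l$. Since $Mz$ is defined over $L(\lambda)$, we get $\td(z,w/K)\geq n$.

For (3), the property fails exactly on the union of the sets $\delta(Z)$, where $Z$ is a variety over $K$ of dimension less than $n$. Partition each $Z$ into smooth varieties on which $\delta$ has constant rank.
\end{proof}

We turn to topology. Given subspaces $A,\Pi_1,\ldots,\Pi_N$ of a space $X$ and $S\subseteq\{1,\ldots,N\}$, let $H_j(X;A,\Pi_S)$ be the homology of $C_*(X)/(C_*(A)+\sum_{k\in S}C_*(\Pi_k))$. This is the homology relative to the union if the subspaces are all open, or are all closed analytic subsets of a manifold. For $N\notin S$ there is a natural exact sequence
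\begin{equation}\label{les}
H_{j+1}(X;A,\Pi_{S\cup\{N\}})\longrightarrow H_j(\Pi_N;A,\Pi_S)\longrightarrow H_j(X;A,\Pi_S).
\end{equation}
Iterating the first arrow gives a natural map $\partial^N:H_{q+N}(X;A,\Pi_1,\ldots,\Pi_N)\to H_q(\bigcap_k\Pi_k,A)$.

\begin{lem}\label{nerve}
\begin{enumerate}
\item If $H_{q+|S|}(X;A,\Pi_S)=0$ for every proper subset $S$, then $\partial^N$ is surjective.
\item If $X\neq\emptyset$ and $H_j(X;\emptyset,\Pi_S)=0$ for all $S$ and all $j<|S|$, then $\bigcap_k\Pi_k\neq\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Use induction on $N$. By \eqref{les}, each vanishing hypothesis passes to $\Pi_N$ with the traces of the other subspaces. In (1), the first arrow of \eqref{les} is surjective for $S=\{1,\ldots,N-1\}$. In (2), $\Pi_N$ is non-empty because $H_0(X,\Pi_N)=0$.
\end{proof}

\begin{lem}\label{morse}
Let $\varphi$ and $\Psi$ be smooth real functions on a complex manifold. Suppose $\Psi$ is plurisubharmonic and the Levi form of $\varphi$ has at least $k$ positive eigenvalues everywhere. Suppose $X_0=\{\varphi\geq\sigma-1,\ \Psi\leq\tau+1\}$ is compact. Let $\gamma$ be a chain of dimension less than $k$ with support $|\gamma|\subseteq\{\varphi\geq\sigma\}$ and boundary in $\{\Psi\geq\tau+1\}$. Then $\gamma$ is zero in $H_*(X_0\cup|\gamma|,\{\Psi>\tau\})$.
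\end{lem}

\begin{proof}
Choose $\sigma'\in(\sigma-1,\sigma)$ and $\tau'\in(\tau,\tau+1)$ so that $\sigma'$, $\tau'$ and $(\sigma',\tau')$ are regular values of $\varphi$, $\Psi$ and $(\varphi,\Psi)$. Then $X_1=\{\varphi\geq\sigma',\ \Psi\leq\tau'\}$ is a compact cobordism, relative to the corner, from its face $\Psi=\tau'$ to its face $\varphi=\sigma'$. Consider
$$\vartheta=\frac{\tau'-\Psi}{(\tau'-\Psi)+(\varphi-\sigma')}.$$
This is $0$ on the first face and $1$ on the second, and it is an angular coordinate near the corner. It has no critical points near the boundary.

At a critical point with value $\vartheta_0$, its Hessian is a negative multiple of the Hessian of $\vartheta_0\varphi+(1-\vartheta_0)\Psi$. The Levi form of the latter function has at least $k$ positive eigenvalues, so its real Hessian does too. Hence a small perturbation of $\vartheta$ is a Morse function with all indices at least $k$, and $H_j(X_1,\{\Psi=\tau'\})=0$ for $j<k$. The same then holds relative to a collar $\{\Psi>\tau''\}$, with $\tau<\tau''<\tau'$. After subdividing $\gamma$ and discarding the simplices in $\{\Psi>\tau''\}$, we have a relative cycle of this pair.
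\end{proof}

\section{Near misses and plurisubharmonic barriers}

The Schanuel property says that $\Gamma_a$ avoids certain varieties, but it gives no lower bound for the distance. This section provides a substitute for such a bound.

From now on $E$ is a large real parameter. Given $C>0$ and a compact set $Q\subseteq\C^n$, a \emph{barrier of depth $\Lambda$} for a set $S\subseteq\C^n$ is a smooth plurisubharmonic function $b$ on the ball $\|z\|<CE$ such that
$$b\leq E\text{ everywhere},\qquad b\geq-E\text{ on }Q,\qquad b\leq-\Lambda E\text{ on }S.$$
The average of barriers of depth $2\Lambda+1$ for two sets is a barrier of depth $\Lambda$ for their union. On an affine variety, $\|p\|$ denotes the norm in a fixed closed affine embedding.

\begin{lem}\label{siegel}
Let $a\in\Gm^n(\C)$ have the Schanuel property over $K$. Let $Z\subseteq G^n$ be closed, irreducible and defined over $K$. Suppose $\dim Z<n$, but $\dim MZ\geq k$ for every projection $M$ of rank $k<n$. Let $\epsilon,C,\Lambda>0$ and let $Q$ be compact. Then there are a dense affine open $Z^\circ\subseteq Z$ over $K$ and $\theta>0$ with the following property. For all large $E$, there is a barrier of depth $\Lambda$ for the set of points within $e^{-\epsilon E}$ of $z(p)$ for some $p$ in
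$$\mathcal{S}=\{p\in Z^\circ:\|p\|\leq e^{\theta E},\ \|\delta(p)/a-1\|\leq e^{-\epsilon E}\}.$$
\end{lem}

\begin{proof}
For $p=(z,w)$ and $u\in\C^n$ write $p*u=(z+u,we^u)$. This parametrises the fibre of $\delta$ through $p$.

Step 1: Let $\mathbf{F}$ be a tuple of polynomials over $K$ whose zero set $Z_1\subseteq G^n$ contains $Z$ and has no rotund subvariety. We claim that there are $\mu,h\geq1$ such that, for all $p$ in some dense affine open subset of $Z$,
\begin{equation}\label{isolated}
\|\mathbf{F}(p*u)\|\geq(2+\|p\|)^{-h}\|u\|^{\mu}\quad\text{whenever }\|u\|\leq(2+\|p\|)^{-h}.
\end{equation}

Let $Z_2$ be the set of $p\in Z_1$ for which $u=0$ is not an isolated zero of $\mathbf{F}(p*u)$. Equivalently, the ideal $(\mathbf{F}(p*u))+(u)^j$ of $\C[[u]]$ has colength at least $j$ for every $j$. So $Z_2$ is Zariski closed and defined over $K$. Suppose a component $Z'$ of $Z_2$ contains $Z$. Through a general point of $Z'$ there is an analytic curve in $Z_1$ on which $\delta$ is constant. It lies in $Z_2$, and so locally in $Z'$. Thus the generic rank $r$ of $\delta$ on $Z'$ is less than $\dim Z'$. Also $r<n$. Take $M$ of rank $k$ with $\dim MZ'+n-k=r$, by Lemma \ref{rank}. Then $k<n$ and $\dim MZ<k$, contrary to assumption.

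So $Z\nsubseteq Z_2$, and at the generic point of $Z$ the ideal $(\mathbf{F}(p*u))$ contains $(u)^\mu$ for some $\mu$. Modulo $(u)^{\mu+1}$, each monomial of degree $\mu$ is therefore a combination of the entries of $\mathbf{F}(p*u)$. The coefficients are polynomial in $u$ and regular on a dense affine open subset of $Z$. For $\|u\|\leq1$, the coefficients are bounded by a power of $2+\|p\|$, and the remainder by such a power times $\|u\|^{\mu+1}$. This gives \eqref{isolated}.

From now on $\mathbf{F}$ is a tuple of generators of the ideal of $Z$, and $\mu$ is its exponent. This depends only on $Z$. Put $C'=3C+4$ and fix an integer $\ell\geq2+2\mu C'\Lambda/\epsilon$.

Step 2: Let $\partial_j=\partial/\partial z_j+w_j\,\partial/\partial w_j$. These operators differentiate along $u\mapsto p*u$, and they preserve the space of polynomials in $K[z,w]$ of degree at most $d$. This space has dimension at least $d^{2n}/(2n)!$, while its restriction to $Z$ has dimension $O(d^{n-1})$. Asking that $\partial^\alpha P$ vanish on $Z$ for all $|\alpha|<2\ell d$ imposes $O(\ell^nd^{2n-1})$ linear conditions. So we can fix $d$ and a non-zero solution $P$ of degree at most $d$.

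Let $\mathbf{P}=(\partial^\alpha P)_{|\alpha|\leq\ell d}$. For $p\in Z$, the tuple $\mathbf{P}(p*u)$ vanishes to order at least $\ell d$ at $u=0$. Suppose the zero set of $\mathbf{P}$ contained a rotund variety $Z'$. By Lemma \ref{rank}, the map $Z'\times\C^n\to G^n$ given by $(p,u)\mapsto p*u$ would be a submersion at some $(p,0)$. Then $P$ would have multiplicity greater than $d$ at $p$, which is impossible. So Step 1 applies to $\mathbf{P}$, with some exponent of its own. Also $\mathbf{P}$ has no zero on $\Gamma_a$, by Lemma \ref{basic}(2). Fix $Z^\circ$ and $h$ that serve for both $\mathbf{F}$ and $\mathbf{P}$.

Step 3: Take $\theta$ small in terms of the choices made so far, and put $\varrho=e^{-2h\theta E}$. We may discard those $p\in\mathcal{S}$ with $\|z(p)\|>CE+1$. Suppose $p,p'\in\mathcal{S}$ and $u=z(p')-z(p)$ has norm at most $\varrho$. The points $p*u$ and $p'$ have the same $z$-coordinates, and their $w$-coordinates have ratios $1+O(e^{-\epsilon E})$. Since $\mathbf{F}(p')=0$, we get $\|\mathbf{F}(p*u)\|\leq e^{-\epsilon E+O(\theta E)}$. By \eqref{isolated},
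\begin{equation}\label{cluster}
\|u\|\leq e^{-\epsilon E/(2\mu)}.
\end{equation}

Choose a maximal $\mathcal{S}_0\subseteq\mathcal{S}$ whose $z$-coordinates are more than $\varrho$ apart. For $p\in\mathcal{S}_0$ put
$$b_0(z)=\log\big(\|\mathbf{P}(z,ae^z)\|^2+e^{-E^2}\big),\qquad b_p(z)=\log\big(\|\mathbf{P}(p*(z-z(p)))\|^2+e^{-E^2}\big).$$
These functions are smooth and plurisubharmonic. On the shell $\varrho/4\leq\|z-z(p)\|\leq\varrho/2$, the two tuples differ by at most $e^{-\epsilon E+O(\theta E)}$ in $C^2$-norm, and the second has norm at least $e^{-O(\theta E)}$ by Step 1. So $b_p-b_0$ has $C^2$-norm at most $e^{-\epsilon E+O(\theta E)}$ there.

Let $\chi_p$ be a cut-off function of $C^2$-norm $O(\varrho^{-2})$, equal to $1$ inside this shell and $0$ outside it. The $\chi_p$ have disjoint supports. For small $\theta$ and large $E$, the function
$$b'=b_0+\sum_{p\in\mathcal{S}_0}\chi_p\cdot(b_p-b_0)+\|z\|^2/E^2$$
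is plurisubharmonic, because the last term absorbs the errors on the shells.

We have $b'\leq C'dE$ on the ball $\|z\|<CE$. Since $Z\cap\Gamma_a=\emptyset$, compactness shows that the $\chi_p$ vanish on $Q$ when $E$ is large. So $b'\geq-O(1)$ on $Q$. Finally, let $z$ be within $e^{-\epsilon E}$ of $z(p')$, with $p'\in\mathcal{S}$. By maximality and \eqref{cluster}, $z$ is within $2e^{-\epsilon E/(2\mu)}<\varrho/4$ of $z(p)$ for some $p\in\mathcal{S}_0$. The vanishing to order $\ell d$ then gives
$$b'(z)\leq-\ell d\epsilon E/\mu+O(\theta E)\leq-\ell d\epsilon E/(2\mu).$$
So $b'/(C'd)$ is the required barrier.
\end{proof}

For the rest of this section and the next, let $U,g,c,a,Y,A$ be as in Theorem \ref{lefschetz}, with $U$ affine and irreducible. Choose a smooth projective compactification $\overline U$ over $K$ such that $D=\overline U\setminus U$ has simple normal crossings and all $z_j$ and $g_i$ extend to morphisms to $\mathbb{P}^1$. Let $A_i=g_i^{-1}(c_i)\subseteq\overline U$. As $c$ is generic over $K$, the divisor $\Delta=D+\sum_iA_i$ is reduced and has simple normal crossings. Fix a metric on $\overline U$, and a finite atlas in which $\Delta$ is a union of coordinate hyperplanes.

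For each component $D_i$ of $D$, put $e_i=-\operatorname{ord}_{D_i}(w)\in\Z^n$ and $r_i(p)=\log^+(1/\dist(p,D_i))$. In a chart in which $D_i=\{\zeta_i=0\}$, we have $w=(\text{units})\cdot\prod_i\zeta_i^{-e_i}$. So, on $U$,
\begin{equation}\label{xi}
\xi(p):=\log|w(p)|=\sum_ir_i(p)e_i+O(1)\in\mathbb{R}^n.
\end{equation}
On the open subset of $\overline U$ where $z$ is finite, the $\omega_j$ are sections of $\Omega^1(\log\Delta)$. Let $B$ be the closed subset of this open set where they are linearly dependent in that bundle.

Given $\kappa>0$, call $p\in U$ an \emph{approximate solution} if $\delta(p)\in ae^uT_p$ for some $\|u\|\leq e^{-\kappa E}$. Here $T_p$ is the subtorus generated by those cocharacters $e_i$ for which $r_i(p)\geq\kappa E$.

\begin{prop}\label{barrier}
Let $\kappa,\epsilon,C,\Lambda>0$ and let $Q\subseteq\C^n$ be compact. For all large $E$, there is a barrier of depth $\Lambda$ for the set of points within $e^{-\kappa E}$ of $z(p)$ for some approximate solution $p$ with $\dist(p,B)\leq e^{-\epsilon E}$.
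\end{prop}

\begin{proof}
We prove this, for all values of the constants, with $B$ replaced by any closed subset $B'\subseteq B$ defined over $\overline{K(c)}$. We use Noetherian induction. The empty case is trivial, and by averaging we may assume $B'$ is irreducible.

Let $J=\{i:B'\subseteq D_i\}$. If a projection $M$ kills $e_i$ for all $i\in J$, then $M(z,w)$ is a morphism wherever $z$ is finite, away from the other $D_i$. Take a general point of $B'$ and a relation $\chi\cdot\omega=0$ there, with $0\neq\chi\in\C^n$. Taking residues gives $\chi\cdot e_i=0$ for $i\in J$. So $\chi\cdot\omega$ is regular at this point. It vanishes on the tangent space of the stratum of $\Delta$ through the point, and hence on that of $B'$. By Lemma \ref{rank}, the image of $B'$ modulo the span of the $e_i$, $i\in J$, is not rotund.

So there is a projection $M$ killing these $e_i$ such that the closure $Z$ of $MB'$ has dimension less than the rank of $M$. Choose $M$ of least rank. Lemma \ref{siegel} applies to $Z$ and $a^M$ over $\overline{K(c)}$. We use it with $\epsilon_1=\min(\epsilon,\kappa)/2$, depth $2\Lambda+1$, radius $\|M\|CE$ and compact set $MQ$. This gives $Z^\circ$ and $\theta$. Let $B''\subsetneq B'$ be the complement of the open set of points that lie on no $D_i$ with $i\notin J$ and map into $Z^\circ$.

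Let $\epsilon'>0$ be small. Suppose $p$ is an approximate solution with $\|z(p)\|\leq CE+1$, with $\dist(p,B')\leq e^{-\epsilon E}$ and with $\dist(p,B'')>e^{-\epsilon'E}$. Let $p'\in B'$ be a nearest point. Both points have distance at least $E^{-O(1)}$ from the poles of $z$. By \L ojasiewicz's inequalities, $\|Mp'\|\leq e^{O(\epsilon'E)}$ in $Z^\circ$, and both points have distance at least $e^{-O(\epsilon'E)}$ from each $D_i$ with $i\notin J$. For small $\epsilon'$ it follows that $M$ kills $T_p$, so that $\delta(p)^M=a^Me^{Mu}$. It also follows that $z$ and $\log\delta^M$ change by at most $e^{-\epsilon E+O(\epsilon'E)}$ between $p$ and $p'$.

Thus $Mp'$ lies in the set $\mathcal{S}$ of Lemma \ref{siegel}, and every $z$ within $e^{-\kappa E}$ of $z(p)$ satisfies $\|Mz-Mz(p')\|\leq e^{-\epsilon_1E}$. The barrier from that lemma, composed with $M$, therefore deals with all such $p$. The remaining $p$ are dealt with by the induction hypothesis for $B''$ and $\epsilon'$, with depth $2\Lambda+1$. Average the two barriers.
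\end{proof}

\section{From approximate solutions to exact ones}

Fix $q\geq0$. Choose a complete simplicial rational fan in $\mathbb{R}^n$ in which each orthant, and each subspace spanned by some of the $e_i$, is a union of cones. Choose non-zero vectors $v_1,\ldots,v_N$, one on each ray. We take them so divisible that $2^{-q-2}v_k$ lies in $\Z^n$ and is an integer combination of any set of $e_i$ whose span contains it. If $n=0$ then $N=0$.

Each $y\in\mathbb{R}^n$ is uniquely $\sum_ky_{(k)}v_k$, with non-negative coefficients supported on one cone. These coefficients are Lipschitz functions of $y$. With $\lambda_k=\|v_k\|_1$, we have $\|y\|_1=\sum_k\lambda_ky_{(k)}$.

Fix $\kappa\in(0,1)$ so small that, for large $E$ and all $p\in U$,
\begin{equation}\label{deep}
\xi(p)_{(k)}\geq E\quad\Longrightarrow\quad v_k\in\operatorname{span}\{e_i:r_i(p)\geq3\kappa E\}.
\end{equation}
This is possible. Indeed, omitting the terms with $r_i(p)<3\kappa E$ from \eqref{xi} changes $\xi(p)$ by $O(\kappa E)$. So the remaining sum has positive $k$th coefficient, and it lies in the stated span, which is a union of cones.

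The larger manifold mentioned in the introduction is
$$U'=\Big\{(p,t)\in U\times\Gm^N(\C):\delta(p)\prod_kt_k^{v_k}=a\Big\}.$$
It is smooth of dimension $\dim U+N-n$, since the $v_k$ span. Put $\Pi_k=\{t_k=1\}$, so that $Y=\bigcap_k\Pi_k$. We write $A$ also for the preimage of $A$. On $U'$ put $x=\log|a|+\re z$ and $s_k=\log|t_k|=s_k^+-s_k^-$, and
$$y=x-\sum_ks_k^+v_k=\xi-\sum_ks_k^-v_k.$$
Define continuous functions $U'\to[0,\infty]$ by
$$\Psi_k=y_{(k)}+\log\frac{2\max(1,|t_k|)}{|1-t_k|},\qquad\Psi=\sum_k\lambda_k\Psi_k+\sum_i\log^+\frac1{|g_i-c_i|}.$$
The function $\Psi$ is infinite exactly on $A\cup\bigcup_k\Pi_k$. Elsewhere it is a Lipschitz convex function of finitely many pluriharmonic functions, because
\begin{equation}\label{convex}
\sum_k\lambda_k\big(y_{(k)}+s_k^+\big)=\max_{\|\chi\|_\infty\leq1}\Big(\chi\cdot x+\sum_k(\lambda_k-\chi\cdot v_k)s_k^+\Big)
\end{equation}
and $\lambda_k-\chi\cdot v_k\geq0$. We thicken $\Pi_k$ and $A$ to the open sets
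$$\Pi_k^*=\{\Psi_k>20E\},\qquad A^*=\bigcup_i\{|g_i-c_i|<e^{-20E}\}.$$

\begin{prop}\label{exact}
There is $\epsilon>0$ such that the following holds for every $C>0$ and all large $E$. Let $\mathcal{Z}\subseteq\{\|z\|\leq CE\}$ be a set such that every approximate solution $p$ with $\dist(z(p),\mathcal{Z})<e^{-\kappa E}$ has $\dist(p,B)>e^{-\epsilon E}$. Put
$$\mathcal{N}=\{(p,t)\in U':z(p)\in\mathcal{Z},\ \|s\|\leq CE\}\cap\bigcap_k\Pi_k^*.$$
Then a class in $H_q(Y\cap\mathcal{N},A)$ that vanishes in $H_q(\mathcal{N},A^*)$ also vanishes in $H_q(Y,A)$.
\end{prop}

\begin{proof}
Call a quantity \emph{negligible} if it is at most $e^{-3\kappa E+O(\epsilon E)}$. The implied constants will not depend on $\epsilon$, $C$ or $E$, and only finitely many occur. We choose $\epsilon$ so that all negligible quantities are less than $e^{-2\kappa E}$. Factors polynomial in $E$ are absorbed, and we note that $\|dz\|=O(1+\|z\|^2)$ on $\overline U$.

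Step 1: We construct some vector fields on
$$O=\{p\in U:\|z(p)\|<CE+1,\ \dist(p,B)>e^{-\epsilon E}\}.$$
Fix a Hermitian metric on the bundle $T\overline U(-\log\Delta)$. The flow of a bounded smooth section preserves each $A_i$ and cannot reach $D$ in finite time. On $O$, let $\eta:\C^n\to T\overline U(-\log\Delta)$ be the right inverse of $\omega$ of least norm. It is smooth, and $\|\eta\|\leq e^{O(\epsilon E)}$ by \L ojasiewicz's inequality.

For each $k$ there is a smooth section $\nu_k$ on $O$, of norm at most $e^{O(\epsilon E)}$, such that $\omega(\nu_k)=v_k$ and $dz(\nu_k)$ is negligible wherever $\xi_{(k)}\geq2E$. By a partition of unity, it is enough to find $\nu_k$ locally. Where $\xi_{(k)}<2E$, take $\eta(v_k)$. Near a point with $\xi_{(k)}>E$, write $v_k=\sum n_ie_i$ as in \eqref{deep} and consider $\nu=-\sum n_i\zeta_i\,\partial/\partial\zeta_i$ in a chart. The $\zeta_i$ that occur are negligible. Hence so are $dz(\nu)$ and $v_k-\omega(\nu)$, and we take $\nu+\eta(v_k-\omega(\nu))$.

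All the motions below pass through approximate solutions whose $z$-coordinates are at negligible distance from $\mathcal{Z}$. By the hypothesis on $\mathcal{Z}$ they stay in $O$, so the flows exist for the times stated.

Step 2: Let $(p,t)\in\mathcal{N}$ and $I=\{k:y_{(k)}>10E\}$. For $k\notin I$ we have $|\log t_k|\leq e^{-9E}$. The $v_k$ with $k\in I$ lie in the smallest cone containing $y$. For $0\leq\tau\leq1$, the vector
\begin{equation}\label{segment}
x-(1-\tau)\sum_ks_kv_k=y+\sum_k\big(\tau s_k^++(1-\tau)s_k^-\big)v_k
\end{equation}
therefore has $k$th coefficient greater than $9E$ for all $k\in I$. At $\tau=0$ this vector is $\xi$, so $p$ is an approximate solution by \eqref{deep}. At $\tau=1$ it is $x$. We now deform $\mathcal{N}$ inside $U'$ in two stages.

First we move $A^*$ into $A$, keeping $t$ fixed. Choose a smooth vector field $\nu'_i$ on $\overline U$, logarithmic along $\Delta-A_i$, with $dg_i(\nu_i')=1$ near $A_i$. The field $\nu_i'-\eta(\omega(\nu_i'))$ is killed by $\omega$. Where $|g_i-c_i|\leq e^{-18E}$, the value of $dg_i$ on it is negligibly close to $1$, and we rescale the field to make this value $1$. Move $p$ along it for complex time $c_i-g_i(p)$, multiplied by a cut-off that is $1$ for $|g_i(p)-c_i|\leq e^{-19E}$ and $0$ for $|g_i(p)-c_i|\geq e^{-18E}$. This changes $z$, $\xi$ and the other $\log|g_j-c_j|$ negligibly. Do this for $i=1,\ldots,m$ in turn.

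Next we adjust $t$. Let $\chi:\mathbb{R}\to[0,1]$ be continuous, equal to $1$ up to $7E$ and to $0$ from $8E$ on. At the starting point put
$$u_k=s_k+\sqrt{-1}\,\chi(x_{(k)})\arg t_k.$$
This is continuous, since $\chi(x_{(k)})\neq0$ implies $k\notin I$. For $0\leq\tau\leq1$, replace $t_k$ by $t_ke^{-\tau u_k}$ and move $p$ along $\sum_ku_k\nu_k$. This preserves $U'$. As long as $z$ has moved by at most $1$, \eqref{segment} shows that $\xi_{(k)}\geq2E$ for $k\in I$. For those $k$ we have $u_k=O(E)$, and for the others $u_k$ is negligible. So $z$ moves negligibly throughout.

Both stages keep $Y$ in $Y$ and $A$ in $A$. For $0\leq j\leq q+2$ put
$$X_j=\Big\{(p,t)\in U\times(S^1)^N:\delta(p)\prod_kt_k^{v_k/2^j}=a,\text{ and }t_k=1\text{ unless }x_{(k)}>6E-j\Big\}.$$
The deformation ends in $X_0$. So the given class is represented in $H_q(Y,A)$ by a chain $\alpha$ with $\alpha\equiv\partial\gamma$ modulo chains in $A$. Here $\gamma$ is a chain in $X_0$ on which $z$ is at negligible distance from $\mathcal{Z}$.

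Step 3: It remains to remove the circles. There need not be a retraction from $X_0$ to $Y$, and this is where we use $\mathbb{F}_2$-coefficients. Let $\sigma:X_j\to X_{j+1}$ be $(p,t)\mapsto(p,t^2)$. It is the identity on $Y=\{t=1\}$. For $P\subseteq X_j$ put $\overline C(P)=C_*(P)/(C_*(P\cap Y)+C_*(P\cap A))$. We measure distances by the coordinate $p\in\overline U$ alone.

\emph{Claim. Let $j\leq q+1$. Suppose $P\subseteq X_j$ has negligible diameter and $z(P)$ is at negligible distance from $\mathcal{Z}$. Then $\sigma:\overline C(P)\to\overline C(P')$ is zero on homology, for some $P'\subseteq X_{j+1}$ within negligible distance of $P$.}

Let $I$ now be the set of $k$ for which $t_k$ is not identically $1$ on $P$, and put $\mathbb{T}=(S^1)^I$. For $k\in I$, we have $x_{(k)}>6E-j-1$ within negligible distance of $P$. On $X_j$ we have $\xi=x$. Applying \eqref{deep} at one point of $P$, we can write $v_k/2^{j+1}=\sum_in_{ki}e_i$ for $k\in I$. The $n_{ki}$ are integers, and only indices $i$ occur for which the chart coordinate $\zeta_i$ is negligible on $P$. For $t\in\mathbb{T}$, let $R_t$ multiply each such $\zeta_i$ by $\prod_kt_k^{-n_{ki}}$. Near $P$, the map $R_t$ preserves $U$ and $A$ and moves points negligibly. It multiplies $\delta$ by $\prod_kt_k^{v_k/2^{j+1}}$, up to a factor negligibly close to $1$.

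Suppose $p$ is near $P$ and $\delta(p)\prod_kt_k^{v_k/2^{j+1}}=ae^{-u}$, with $t\in\mathbb{T}$ and $u$ negligible. Let $\Phi_\tau(p,t)\in U$ be the result of moving $p$ along $\eta(u)$ for time $\tau$. Then $(\Phi_1(p,t),t)\in X_{j+1}$. Define
$$\pi(p,t)=\Phi_1(R_{t^2}p,1)\in Y\quad\text{on }P,\qquad\iota(p,t)=\big(\Phi_1(R_t^{-1}p,t),t\big)\quad\text{on }\pi(P)\times\mathbb{T}.$$
The maps
$$(p,t)\longmapsto\Big(\Phi_1\big(R_{t^2}^{-1}\Phi_\tau(R_{t^2}p,1),\,t^2\big),\,t^2\Big),\qquad0\leq\tau\leq1,$$
form a homotopy from $\sigma$ to $(p,t)\mapsto\iota(\pi(p,t),t^2)$. It fixes $P\cap Y$, preserves $A$ and moves points negligibly. So, on homology, $\sigma$ factors through the endomorphism of $H_*(\pi(P),A)\otimes H_*(\mathbb{T},1)$ induced by squaring on $\mathbb{T}$. With $\mathbb{F}_2$-coefficients this is zero, which proves the claim.

Subdivide $\gamma$ so that its simplices have negligible diameter. For each $j$-dimensional face $f$ of one of these simplices, we construct $h(f)\in\overline C_{j+1}(X_{j+1})$, within negligible distance of $f$, such that
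$$\partial h(f)=\sigma^{j+1}f+\sigma h(\partial f).$$
We take $h(f)=0$ if $f$ lies in $Y$ or in $A$. Otherwise, by induction on $j$, the chain $\sigma^jf+h(\partial f)$ is a cycle of $\overline C(X_j)$ of negligible diameter, and the claim provides $h(f)$. Since $\gamma$ is a cycle of $\overline C(X_0)$, we get $\sigma^{q+2}\gamma=\partial h(\gamma)+\gamma_Y+\gamma_A$, for some chains $\gamma_Y$ in $Y$ and $\gamma_A$ in $A$. Taking boundaries gives $\alpha\equiv\partial\gamma_Y$ modulo chains in $A$.
\end{proof}

\section{Proofs of the main results}

We begin with the Lefschetz theorem, from which the other results follow quickly.

\begin{proof}[Proof of Theorem \ref{lefschetz}]
We use induction on $n$ and, for fixed $n$, on $\dim U$, with all other data allowed to vary. We may assume $U$ is irreducible. Fix $0\leq q<\rho$.

Step 1: We may replace $U$ by any dense open subset defined over $K$. To see this, let $Z\subseteq U$ be closed, smooth, defined over $K$ and of codimension $e\geq1$. By the genericity of $c$, and Lemma \ref{basic}(3) over $\overline{K(c)}$, the set $Y$ is a manifold in which $A$ has normal crossings, and $Y\cap Z$ is a submanifold of codimension $e$ transverse to the strata of $A$. The Thom isomorphism gives an exact sequence
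$$H_q(Y\setminus Z,A)\longrightarrow H_q(Y,A)\longrightarrow H_{q-2e}(Y\cap Z,A).$$
The rank of $(\delta,g)$ on $Z$ is everywhere at least $n+\rho-e$, so the last group vanishes by induction. Any proper closed subset can be removed in this way, one smooth stratum at a time.

The image of $(z,w,g)$ has dimension at least $n+\rho$. So, by Noether normalisation, we may assume that $U$ is affine and that $K[U]$ is integral over
$$K[z,w^{\pm1},g,F^{-1},f_1,\ldots,f_d].$$
Here $F\in K[z,w^{\pm1},g]$ has no zero on $U$, the $f_i$ lie in $K[U]$, and $d\leq\dim U-n-\rho$. We now adopt the notation of Sections 3 and 4.

Step 2: Let $S$ be a proper subset of $\{1,\ldots,N\}$. We show that $H_{q+|S|}(U';A,\Pi_S)=0$. Choose $j\notin S$. For this step only, change basis in $\Z^n$ so that $v_j=(l,0,\ldots,0)$ with $l\geq1$. By Lemma \ref{basic}(4), there are $\gamma_k$ for $k\in S$, algebraically independent over $K(c)$, such that $a$ has the Schanuel property over $K(c,\gamma)$. Put $\gamma_k=1$ for $k\notin S$ and $a'=a\prod_k\gamma_k^{v_k}$. Fix an $l$th root of $a_1'$ and set
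$$t_k'=\gamma_kt_k\quad(k\neq j),\qquad t_j'=t_j(a_1')^{-1/l}e^{-z_1/l},\qquad w'=w\prod_k(t_k')^{v_k}.$$
In the coordinates $(p,t')$, the equations of $U'$ become
$$w_1'=1,\qquad w_i'=a_i'e^{z_i}\quad(2\leq i\leq n).$$

The first equation defines a smooth variety $\widehat U$ over $K$, which is \'etale over $U\times\Gm^{N-1}$. Equip it with the map $(z_i,w_i')_{i\geq2}$ to $G^{n-1}$ and the functions $(g,(t_k')_{k\in S})$. The rank hypothesis holds with $\rho+|S|$ in place of $\rho$. Indeed, the directions along $U$ contribute at least $n-1+\rho$, and the $dt_k'$ with $k\in S$ are independent and vanish on those directions. For $k\in S$, the set $\Pi_k$ is given by $t_k'=\gamma_k$. By Lemma \ref{basic}(1), the case $n-1$ of the theorem applies to $\widehat U$ and gives the stated vanishing.

Let $\alpha\in H_q(Y,A)$. By Lemma \ref{nerve}(1), there are a compact set $Q\subseteq U'$ and a class $\beta\in H_{q+N}(Q;A,\Pi_1,\ldots,\Pi_N)$ such that $\partial^N\beta$ represents $\alpha$. If $n=0$ then this holds trivially.

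Step 3: We construct a function to which Lemma \ref{morse} applies. Integrality gives constants $C_1,C_2>0$ such that, on $U$,
$$\log(1+\|p\|^2)\leq C_1\log\frac{1+\|f\|^2}{|F|}+C_2\Big(\log(2+\|z\|)+\|\xi\|+\sum_i\log^+|g_i-c_i|\Big).$$
On the set $\{\Psi<\infty\}\subseteq U'$, consider the pluriharmonic function
$$\psi=\sum_k\log\frac{|t_k|^{1/2}}{|1-t_k|}-\sum_i\log|g_i-c_i|\ \leq\ \Psi-\frac12\sum_k|s_k|-\sum_i\log^+|g_i-c_i|.$$
Put
$$\varphi_0=\log(1+\|p\|^2+\|t\|^2)+2C_1\log\frac{|F|}{1+\|f\|^2}+C_3\psi.$$
The first term is strictly plurisubharmonic, and the Levi form of the second has rank at most $d$. So the Levi form of $\varphi_0$ has at least $\dim U'-d\geq N+\rho$ positive eigenvalues. Also $\varphi_0$ is bounded below on $Q\cap\{\Psi<\infty\}$. Since $\|y\|_1\leq\Psi$, both $\|\xi\|$ and $\|\re z\|$ are $O(1+\Psi+\|s\|)$. So we can fix $C_3$ and $C_4$ such that
\begin{equation}\label{upper}
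\varphi_0\leq C_4\big(\Psi+\log(2+\|z\|)\big)-\log(1+\|p\|^2)-\|s\|-2\|\re z\|.
\end{equation}

By smoothing the convex function described at \eqref{convex}, we obtain a smooth plurisubharmonic $\widetilde\Psi$ on $\{\Psi<\infty\}$ with $|\widetilde\Psi-\Psi|\leq1$. Extend it by $\infty$, and put $\tau=20E(m+\sum_k\lambda_k)+1$. Then
\begin{equation}\label{exit}
\{\widetilde\Psi>\tau\}\subseteq A^*\cup\bigcup_k\Pi_k^*.
\end{equation}

Put $\Lambda=20C_4(m+\sum_k\lambda_k)+5$ and $R=4\Lambda E$. Let $\epsilon$ be given by Proposition \ref{exact}, and take $E$ large. Proposition \ref{barrier} gives a barrier $b$ of depth $\Lambda$ on the ball $\|z\|<R$, with compact set $z(Q)$. On $\{\Psi<\infty,\ \|z\|<R\}$ put
$$\varphi=\varphi_0+\frac1R\re\sum_jz_j^2+b(z).$$
Its Levi form still has at least $N+\rho$ positive eigenvalues, and $\varphi\geq-2E$ on $Q$.

Consider $X=\{\varphi\geq-2E-1,\ \widetilde\Psi\leq\tau+1\}$. On the ball we have $\re\sum_jz_j^2\leq2R\|\re z\|-\|z\|^2$. So \eqref{upper} shows that, on $X$ and for large $E$,
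$$\log(1+\|p\|^2)+\|s\|+\|z\|^2/R\ \leq\ (\Lambda-2)E+b(z).$$
As $b\leq E$, it follows that $p$ is bounded, $\|s\|\leq\Lambda E$ and $\|z\|\leq R/2$ on $X$. Hence $X$ is compact. It also follows that $b(z)>-\Lambda E$ on $X$. Thus both $X$ and $Q$ lie in
$$W=\{(p,t)\in U':z(p)\in\mathcal{Z},\ \|s\|\leq R\},\qquad\text{where }\mathcal{Z}=\{\|z\|\leq R/2,\ b(z)>-\Lambda E\}.$$

Step 4: Represent $\beta$ by a chain in $Q$, subdivide it finely and discard the simplices contained in $\{\widetilde\Psi>\tau+1\}$. Since $q+N<\rho+N$, Lemma \ref{morse} applies to what remains, with $\sigma=-2E$. By \eqref{exit}, $\beta$ vanishes in $H_{q+N}(W;A^*,\Pi_1^*,\ldots,\Pi_N^*)$. By naturality, $\partial^N\beta$ vanishes in $H_q(\mathcal{N},A^*)$, where $\mathcal{N}=W\cap\bigcap_k\Pi_k^*$. By the choice of $b$, the set $\mathcal{Z}$ satisfies the hypothesis of Proposition \ref{exact} with $C=4\Lambda$. Therefore $\alpha=0$.
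\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $V$ meets $\Gamma_a$, then it contains a rotund variety by Lemma \ref{basic}(2), and so it is rotund.

Conversely, let $V$ be rotund and suppose first that $\dim V=n$. By Lemma \ref{rank}, $\delta$ is a submersion on a smooth dense open $U\subseteq V$ defined over $K$. Put $\Pi_j=\{p\in U:\delta_j(p)=a_j\}$. By Lemma \ref{basic}(4), there are $\gamma_1,\ldots,\gamma_n$, algebraically independent over $K$, such that $a$ has the Schanuel property over $K(\gamma)$.

For $S\subseteq\{1,\ldots,n\}$, apply Theorem \ref{lefschetz} to $U\times\Gm^{S}$, with the map $(z_j,w_j/t_j)_{j\in S}$, the functions $g=t$, the values $c=(\gamma_j)_{j\in S}$ and the point $(a_j/\gamma_j)_{j\in S}$. The rank is $2|S|$ everywhere. The solution set projects isomorphically onto $U$, and $A$ corresponds to $\bigcup_{j\in S}\Pi_j$. So $H_q(U;\emptyset,\Pi_S)=0$ for $q<|S|$. By Lemma \ref{nerve}(2), $U$ meets $\Gamma_a$. By the Schanuel property, every point of the intersection is generic in $V$ over $K$.

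If $\dim V=n+d$, choose $g=(g_1,\ldots,g_d)$ among the coordinate functions so that $(\delta,g)$ is a local isomorphism on a smooth dense open $U\subseteq V$ defined over $K$. Choose $c_1,\ldots,c_d$, algebraically independent over $K$, such that $a$ has the Schanuel property over $K(c)$. The closure of a component of $U\cap\{g=c\}$ is rotund, of dimension $n$ and defined over $\overline{K(c)}$. So it contains a point of $\Gamma_a$ of transcendence degree $n$ over $K(c)$. This point has transcendence degree $n+d$ over $K$.
\end{proof}

Corollary \ref{explicit} now follows from Proposition \ref{examples}.

\begin{proof}[Proof of Theorem \ref{qm}]
Partition $W$ into finitely many smooth varieties $U$ over $K$ on each of which $(\delta,t)$ has constant rank. By Lemma \ref{basic}(3), $\delta$ is a submersion along $Y=U\cap\{\delta=a\}$. We may assume $Y\neq\emptyset$. If the rank is $n$, then $t$ is locally constant on $Y$ and $t(Y)$ is countable. If the rank is $n+1$, then by Lemma \ref{basic}(4) we can apply Theorem \ref{lefschetz}, with $g=t$ and $\rho=1$, for all but countably many $c\in\C$. For these $c$, every connected component of $Y$ meets $\{t=c\}$.
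\end{proof}

We end by indicating what prevents us from taking $a=(1,\ldots,1)$. The barrier has to be bounded below on the compact set supplied by the induction, and for this we used that overdetermined systems have no exact solutions. For the untwisted exponential they can have infinitely many, as does the system $2\pi\sqrt{-1}\,z_2=z_1^2$, $e^{z_1}=e^{z_2}=1$. One would need to choose the class $\beta$ away from the fibres over all such points at once, and we do not know how to do this.

\end{document}
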